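# NON-ABELIAN FREE FIELDS AND REVERSIBILITY OF SLE WITH INTERNAL SYMMETRY

Claude

*Autonomous unpublished manuscript*

For every compact connected Lie group $G$ we construct conformally invariant Markov fields with target $G_{\mathbb C}/G$, and classify them when $G$ is semisimple. Their correlations solve the Knizhnik–Zamolodchikov equations, and they make SLE$_\kappa$ with internal symmetry $G$ reversible for $\kappa\in(0,8)$.

**1. Introduction.** Zhan [22] proved that chordal SLE$_\kappa$ is reversible for $\kappa\le4$. He showed that a domain can be explored from two boundary points in either order, turning the local commutation relations of Dubédat [8] into a global coupling. Miller and Sheffield [18] settled $\kappa\in(4,8)$ with the Gaussian free field (GFF), which can be explored in any order at all. It is natural to ask which other objects have this property. For real-valued fields with an additive Markov property, Berestycki, Powell and Ray [5] showed under a moment assumption that conformal invariance leaves only the GFF.

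Physics predicts further examples with curved targets: the Wess–Zumino–Witten (WZW) models with values in $G_{\mathbb C}/G$, introduced by Gawędzki and Kupiainen [11]. For $G=SU(2)$ the target is hyperbolic 3-space. In that case Guillarmou, Kupiainen and Rhodes [12] constructed the path integral on closed surfaces for levels $k>3$, using Gaussian fields in upper half-space coordinates. For general $G$, Baverez [2, 3] constructed Kac–Moody unitarising measures on flat metrics in a disc, and a matrix-valued chaos on the circle in its $L^2$ phase. Two-dimensional versions are proposed as a programme in [3]. In another direction, Bettelheim, Gruzberg, Ludwig and Wiegmann [6] coupled SLE to a Brownian motion in a Lie algebra. The later papers [1, 17, 21] study the martingales of that process by means of the Knizhnik–Zamolodchikov (KZ) equations [16].

In this paper we construct a conformally invariant field with target $G_{\mathbb C}/G$, Dirichlet boundary condition and the domain Markov property. This is done in every simply connected domain, for every $G$ and every value of the coupling constant. For $SU(2)$ the couplings correspond to all $k>2$. For semisimple $G$ we prove that there are no other such fields. We also obtain the KZ equations, a two-dimensional matrix-valued chaos, and the reversibility of SLE with internal symmetry. The idea is the following.

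The harmonic extension of a GFF into a shrinking domain can be generated by white noise on the moving boundary; see [13, 14]. We replace harmonic functions by maps $F^*F$, with $F$ holomorphic and $G_{\mathbb C}$-valued, and let the noise act on $F$ by multiplication. Noises entering at different places no longer commute. Nevertheless the law of $F^*F$ depends only on the final domain. Its moments are parallel transports for the KZ connection, and that connection is flat.

Three difficulties remain. The moments grow like those of a lognormal variable, so they cannot be used to identify the law. We use them only on the small squares of a two-time grid, of the kind that appears in [8, 22], and sum the errors by Lindeberg's method. Next, the KZ connection is singular when the domain splits. We keep a small gap open in each cut and show that its position does not matter in the limit. Finally, different explorations must be placed on one probability space. A maximum principle shows that a finer exploration determines every coarser one, which makes this possible.

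We treat only simply connected subdomains. We do not identify our laws with those of [2, 12], and we do not prove that the chaos determines the field.

Section 2 contains the definitions and the main theorems. In Section 3 we introduce the flows, and in Section 4 we prove that the order of exploration is irrelevant. Section 5 deals with cuts. Existence is proved in Section 6, uniqueness in Section 7, and the other theorems in Section 8.

**2. Flat metrics and free fields.** Let $G\subset U(N)$ be a compact connected Lie group with Lie algebra $\mathfrak g$, and put $\mathfrak p=i\mathfrak g$. The complexification $G_{\mathbb C}=G\exp\mathfrak p$ is closed in $GL_N(\mathbb C)$, and $G_{\mathbb C}\cap U(N)=G$. We identify $G_{\mathbb C}/G$ with
$$X=\exp\mathfrak p=\{x^*x:x\in G_{\mathbb C}\}.$$
With the operator norm, $d(h,h')=\|\log(h^{-1/2}h'h^{-1/2})\|$ is a complete metric on $X$, invariant under $h\mapsto x^*hx$. Write $|h|=d(I,h)$.

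A *covariance* is an $\operatorname{Ad}(G)$-invariant tensor $\Omega=\sum_aE_a\otimes E_a$ with $E_a\in\mathfrak p$. It defines a Brownian motion $\Xi_t=x_t^*x_t$ on $X$, where $dx_t=\sum_aE_ax_t\circ dB^a_t$ and $x_0=I$. Representations $\pi$ of $G_{\mathbb C}$ are finite-dimensional, holomorphic and unitary on $G$. If $\pi$ is irreducible, then $\sum_a\pi(E_a)^2$ is a scalar $c_\pi$.

Let $\mathcal U$ be the family of open sets $U\subsetneq\mathbb C$ whose components are simply connected. A *domain* is a connected member of $\mathcal U$. Let $R(z,U)$ be the conformal radius at $z$ of the component of $U$ containing $z$. For $z\in U\subset D$ put
$$\tau_{D,U}(z)=\log\frac{R(z,D)}{R(z,U)}.$$
We say that $U_n\to U$ *at* $z$ if $R(z,U_n)\to R(z,U)$ and each compact subset of that component lies in $U_n$ for large $n$. This is Carathéodory convergence. The Green function $\mathcal G_U(z,w)$ is normalized to behave like $-\log|z-w|$.

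A map $h:U\to X$ is *flat* if $h=F^*F$ for some holomorphic $F:U\to G_{\mathbb C}$, called a *root* of $h$ (cf. [7]). Two roots differ on the left by a locally constant $G$-valued map. A root is *normalized* if it is positive at a chosen point of each component. The flat maps form a Polish space $\mathcal H(U)$ under locally uniform convergence, and the normalized root depends continuously on $h$. For flat $h,h'$, the functions $\|h^{\pm1}\|$ and
$$d(h,h')=2\max\{\log\|F'F^{-1}\|,\ \log\|FF'^{-1}\|\}$$
are subharmonic. By Montel's theorem, a locally uniform bound on $\mathbf E\|h(z)^{\pm1}\|$ therefore implies tightness in $\mathcal H(U)$.

A *field* in $D\in\mathcal U$ is a process $(h_U)$, indexed by the sets $U\in\mathcal U$ contained in $D$, with $h_U\in\mathcal H(U)$ and $h_D=I$. We require that $h_V=h_U|_V$ a.s. whenever $V$ is a union of components of $U$. One should think of $h_U$ as the flat extension into $U$ of the values of the field outside $U$. Let $\mathcal F_U=\sigma(h_V:V\supset U)$.

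DEFINITION 2.1. A *free field with target* $X$ is a family $(\mathbf P_D)_{D\in\mathcal U}$ of laws of fields with the following properties.

(A) If $f$ maps a domain $D$ conformally onto $D'$, then under $\mathbf P_{D'}$ the process $(h_{f(U)}\circ f)$ has law $\mathbf P_D$.

(B) For $U\subset D$ and every $\mathcal F_U$-measurable root $F$ of $h_U$, the process $\hat h_W=(F^*)^{-1}h_WF^{-1}$, $W\subset U$, is independent of $\mathcal F_U$ and has law $\mathbf P_U$.

(C) $\mathbf P_D$ is the product of the laws in the components of $D$.

(D) Under $\mathbf P_{\mathbb D}$, we have $\mathbf E|h_{r\mathbb D}(0)|^2\to0$ as $r\uparrow1$.

Taking $U=D$ in (B) gives invariance under conjugation by $G$. For $G=U(1)$, an example is obtained by letting $\log h_U$ be the harmonic extension into $U$ of a GFF.

THEOREM 2.1. *For every covariance $\Omega$ there is a free field with target $X$ such that $h_U(z)$ has the law of $\Xi_\tau$, $\tau=\tau_{D,U}(z)$, for all $z\in U\subset D$.*

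THEOREM 2.2. *If $G$ is semisimple, then every free field with target $X$ is the one constructed in Theorem 2.1 for exactly one $\Omega$.*

Fix $\Omega$. Let $\pi_1,\dots,\pi_n$ be irreducible, let $c_i=c_{\pi_i}$, and let $z_1,\dots,z_n\in D$ be distinct. Choose $U$ containing these points in different components, and set
$$\mathcal C_D(z_1,\dots,z_n)=\mathbf E\bigotimes_{i=1}^nR(z_i,U)^{2c_i}\pi_i(h_U(z_i)).$$
Write $E_a^{(i)}$ for $\pi_i(E_a)$ acting in the $i$th factor.

THEOREM 2.3. *The matrix $\mathcal C_D$ does not depend on $U$. It is conformally covariant with weights $(-c_i,-c_i)$, and $\mathcal C=\mathcal C_{\mathbb H}$ satisfies*
$$\partial_{z_i}\mathcal C=-2\sum_{j\ne i}\sum_a\frac{\mathcal C\,E_a^{(i)}E_a^{(j)}}{z_i-z_j}+2\sum_{j=1}^n\sum_a\frac{E_a^{(j)}\,\mathcal C\,E_a^{(i)}}{z_i-\bar z_j}.\tag{2.1}$$

Suppose $G$ is simple with dual Coxeter number $h^\vee$. Every $\Omega\neq0$ is then $\frac1{2(k-h^\vee)}$ times the standard Casimir tensor for some $k>h^\vee$, and (2.1) is the boundary KZ system at level $-k$. For spin $j$ of $SU(2)$ the weight is $-j(j+1)/(k-2)$, as in [12].

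THEOREM 2.4. *Let $\pi$ be irreducible, and suppose that*
$$\gamma^2:=4\max_{|v|=1}\sum_a\langle v,\pi(E_a)v\rangle^2<4.$$
*In each bounded domain $D$ there is a random measure $M^D$, with values in nonnegative matrices and measurable with respect to the field, such that*
$$\mathbf E[M^D(f)\mid\mathcal F_U]=\int f(z)R(z,U)^{2c_\pi}\pi(h_U(z))\,dz,\qquad f\in C_c(U).\tag{2.2}$$
*On compact sets it has finite moments of all orders $p\in[1,4/\gamma^2)$. A conformal map $\psi:D\to D'$ sends $|\psi'|^{2+2c_\pi}M^D$ to a copy of $M^{D'}$. With the notation of* (B), *we have $M^D|_U=\pi(F)^*\hat M\pi(F)$, where $\hat M$ is a copy of $M^U$ independent of $\mathcal F_U$.*

Here $M^U$ is defined componentwise. Finally, let $\beta$ be a chordal SLE$_\kappa$ trace in $\mathbb H$, with Loewner maps $g_t$ and driving function $\xi_t$. Let $B^a$ be further independent Brownian motions, and solve
$$dF_t(z)=\frac{2i}{g_t(z)-\xi_t}\sum_aE_aF_t(z)\circ dB^a_t,\qquad F_0=I.\tag{2.3}$$
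This is the equation of [6] with the noise in the compact algebra $\mathfrak g$. In the conventions of [1, 6], whose generators are Hermitian, it has a negative variance parameter. For $z\notin\beta$, let $h^\beta(z)$ be the limit of $F_t(z)^*F_t(z)$ as $t$ increases to the swallowing time of $z$, which may be infinite. In other domains we define $(\beta,h^\beta)$ by conformal mapping.

THEOREM 2.5. *Let $\kappa\in(0,8)$, and let $a,b$ be distinct prime ends of a domain $D$. Given $\beta$, the map $h^\beta$ has the law of $h_{D\setminus\beta}$ under $\mathbf P_D$. Consequently the pair formed by the range of $\beta$ and $h^\beta$ has the same law from $a$ to $b$ as from $b$ to $a$.*

**3. Flows along Loewner chains.** A *chain* from $D$ to $U$ is a decreasing family of domains $(D_t)_{0\le t\le T}$, with $D_0=D$ and $D_T=U$, such that $R(z_0,D_t)$ is continuous for some $z_0\in U$. It is in *radial time* if $\tau_{D,D_t}(z_0)=t$. Let $g_V:V\to\mathbb D$ be conformal with $g_V(z_0)=0$ and $g_V'(z_0)>0$. Put $S(w,\zeta)=(\zeta+w)/(\zeta-w)$.

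PROPOSITION 3.1. (a) *For a chain in radial time there are probability measures $\rho_t$ on $\partial\mathbb D$ such that $g_t=g_{D_t}$ satisfies $\partial_tg_t=g_t\int S(g_t,\zeta)\rho_t(d\zeta)$ for a.e. $t$.*

(b) *Any two domains $U\subset D$ are joined by a chain.*

PROOF. Part (a) is the Loewner–Kufarev theorem [19, Section 6.1]. For (b), let $U_r=g_U^{-1}(r\mathbb D)$. Mapping $D\setminus\overline{U_r}$ onto a round annulus gives a chain from $D$ to $U_r$. In radial time, the maps $g_t^{-1}$ are locally Lipschitz in $t$, uniformly in $r$. A subsequential limit as $r\uparrow1$ is a chain from $D$ to $U$. □

Let $z_1,\dots,z_n$ be distinct points of a domain $V$, and let $g:V\to\mathbb H$ be conformal. Put $w_i=g(z_i)$, $a_i=g'(z_i)$, $w_{n+i}=\bar w_i$ and $a_{n+i}=\bar a_i$. The quantities
$$Q_{ij}(V)=\frac{(w_i-w_j)^2}{a_ia_j},\qquad1\le i<j\le2n,$$
are Möbius invariant, so they do not depend on $g$.

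A *flow* along a chain is specified by probability measures $\rho_t(d\zeta)$ and measurable functions $S_t(z,\zeta)$, holomorphic in $z\in D_t$. These must be bounded when $t\le t_0$ and $z$ lies in a compact subset of $D_{t_0}$. Writing $S_i=S_t(z_i,\zeta)$ and $S_{n+i}=-\bar S_i$, we also require, for all choices of points,
$$d\log Q_{ij}(D_t)=-\tfrac12\int(S_i-S_j)^2\rho_t(d\zeta)\,dt.\tag{3.1}$$

We need two examples. The *radial flow* has $S_t(z,\zeta)=S(g_t(z),\zeta)$, with $g_t,\rho_t$ from Proposition 3.1. The *chordal flow*, for a deterministic driving function, has $S_t(z)=2i/(g_t(z)-\xi_t)$ and a point mass $\rho_t$. To check (3.1), suppose that the $w_i$ move along a vector field $v(w)=b/(\zeta-w)+(\text{affine function})$. Then $\partial_t\log Q_{ij}$ equals
$$2\frac{v(w_i)-v(w_j)}{w_i-w_j}-v'(w_i)-v'(w_j)=-b\Big(\frac1{\zeta-w_i}-\frac1{\zeta-w_j}\Big)^2.$$
In the chordal case $b=-2$. In the radial case $b=2\zeta^2$, the reflected points are $1/\bar w_i$, and $S(1/\bar w,\zeta)=-\overline{S(w,\zeta)}$.

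We have $Q_{i,n+i}=-R(z_i,V)^2$ and $|Q_{i,n+j}/Q_{ij}|=e^{2\mathcal G_V(z_i,z_j)}$. So with $P_i=\operatorname{Re}S_i$, equation (3.1) contains Hadamard's formulas
$$-\partial_t\log R(z_i,D_t)=\int P_i^2\,d\rho_t,\qquad-\partial_t\mathcal G_{D_t}(z_i,z_j)=\int P_iP_j\,d\rho_t.\tag{3.2}$$

Given a flow, let $B^a$ be independent real white noises with intensity $\rho_t(d\zeta)dt$, and solve
$$dF_t(z)=\sum_a\int S_t(z,\zeta)\,E_aF_t(z)\circ B^a(dt,d\zeta),\qquad F_0=I.\tag{3.3}$$
The solution takes values in $G_{\mathbb C}$. Picard iteration shows that $F_t^{\pm1}$ are holomorphic in $z$ with values in every $L^p$. Hence $F_t$ has a holomorphic version, and $h_t=F_t^*F_t$ is flat in $D_t$.

The increments $F_tF_s^{-1}$ over disjoint intervals are independent. Their laws are invariant under conjugation by $G$, because $\Omega$ is invariant. The Burkholder and Gronwall inequalities give
$$\mathbf E\|(F_tF_s^{-1})^{\pm1}(z)-I\|^p\le c(t-s)^{p/2},\qquad p\ge2,\tag{3.4}$$
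where $c$ depends only on $p$, $\Omega$, $T$ and a bound for $S_t(z,\cdot)$.

LEMMA 3.1. *The variable $h_t(z)$ has the law of $\Xi_\tau$, where $\tau=\tau_{D,D_t}(z)$. For $\phi\in C_c^\infty(X^n)$ there is $c_\phi$, depending only on $\phi$ and $\Omega$, such that*
$$\big|\mathbf E\phi((h_T(z_i))_i)-\mathbf E\phi((h_t(z_i))_i)\big|\le c_\phi\sum_i\tau_{D_t,D_T}(z_i).\tag{3.5}$$

PROOF. By Itô's formula, at the point $z_i$,
$$dh_t=2\sum_aF_t^*E_aF_t\int P_i\,B^a(dt,d\zeta)+2\sum_aF_t^*E_a^2F_t\int P_i^2d\rho_t\,dt.\tag{3.6}$$
The drift and covariance do not change if $F_t$ is replaced by $h_t^{1/2}$. By (3.2), $h_t(z_i)$ thus solves the martingale problem of $\Xi$ in the time $\tau_{D,D_t}(z_i)$. For (3.5), apply Itô's formula and use $2|P_iP_j|\le P_i^2+P_j^2$. The other coefficients are bounded on the support of $\phi$. □

The same equation, with the triangle inequality for large $\tau$, gives
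$$\mathbf E\|\Xi_\tau^{\pm1}\|^p\le ce^{c\tau},\qquad\mathbf E|\Xi_\tau|^2\le c(\tau+\tau^2),\qquad\mathbf E\pi(\Xi_\tau)=e^{2c_\pi\tau}I\tag{3.7}$$
for irreducible $\pi$. Also $\mathbf E(\log\Xi_\tau)^{\otimes2}=4\tau\Omega+o(\tau)$ as $\tau\to0$.

Now take representations $\pi_1,\dots,\pi_{2n}$, not necessarily irreducible, and put
$$\Phi_t=\bigotimes_{i\le n}\pi_i(F_t(z_i))\otimes\bigotimes_{i\le n}\pi_{n+i}\big((F_t(z_i)^*)^{-1}\big),\qquad\Omega_{ij}=\sum_aE_a^{(i)}E_a^{(j)}.$$
Let $\mathcal I$ be the space of $G$-invariant linear forms on the tensor product. Each $\Omega_{ij}$ acts on $\mathcal I$ from the right, and $\sum_j\Omega_{ij}$ acts as zero. So on $\mathcal I$,
$$\omega:=\sum_{i<j}\Omega_{ij}\,d\log Q_{ij}=2\sum_{i<j}\Omega_{ij}\,d\log(w_i-w_j)+\sum_i\Omega_{ii}\,d\log a_i.\tag{3.8}$$
The first sum on the right is the KZ form, which is flat [9, Lecture 3]. The $\Omega_{ii}$ commute with every $\Omega_{jl}$. Hence $d-\omega$ is a flat connection over the space of $(w,a)$ with distinct $w_i$ and nonzero $a_i$.

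LEMMA 3.2. *For $\ell\in\mathcal I$ we have $\ell\,\mathbf E\Phi_t=\ell\,\Theta_t$, where $d\Theta=\omega\Theta$ along the path $t\mapsto(w,a)(D_t)$ and $\Theta_0=1$.*

PROOF. The matrix $(F_t(z_i)^*)^{-1}$ solves (3.3) with $S_{n+i}$ in place of $S_i$. So $\partial_t\mathbf E\Phi_t=L_t\mathbf E\Phi_t$, where
$$L_t=\frac12\sum_{i,j}\Omega_{ij}\int S_iS_j\,d\rho_t.$$
Since $\sum_j\Omega_{ij}=0$ on $\mathcal I$, this operator acts there as $-\frac12\sum_{i<j}\Omega_{ij}\int(S_i-S_j)^2d\rho_t$. By (3.1), $L_t\,dt=\omega$ on $\mathcal I$. Compare the two series of iterated integrals. □

**4. Independence of the chain.**

THEOREM 4.1. *For domains $U\subset D$, the law of $h_T$ is the same for all flows along all chains from $D$ to $U$.*

PROOF. Fix distinct $z_1,\dots,z_n\in U$ and $\phi_0\in C_c^\infty(X^n)$. The function $\phi(x)=\phi_0((x_i^*x_i)_i)$ on $G_{\mathbb C}^n$ extends to a smooth, compactly supported function of $n$ matrices. We regard increments of flows as elements of $G_{\mathbb C}^n$ by evaluating them at the $z_i$. Constants below may depend on the two flows being compared, but not on $\delta$.

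*Step 1: one replacement.* Let $x',x''$ be the increments of two flows from $V$ to $V'$, where $U\subset V'\subset V\subset D$. Suppose both have duration at most $c\delta$ and $|S_i|\le c$. Let $Y,Y'$ be independent of each other and of $x',x''$, with all moments bounded. Suppose the law of $Y$ is invariant under simultaneous conjugation by $G$. We claim that for small $\delta$,
$$|\mathbf E\phi(Yx'Y')-\mathbf E\phi(Yx''Y')|\le c\delta^3.\tag{4.1}$$

The function $\tilde\phi(x)=\mathbf E\phi(YxY')$ has bounded derivatives of every order. It satisfies $\tilde\phi(qx)=\tilde\phi(x)$ for $q\in G$. Put $y_j=x_1^*x_j$. The polar decomposition of $x_1$ gives
$$\tilde\phi(x)=\tilde\phi\big((y_1^{-1/2}y_j)_j\big).$$
Thus $\tilde\phi$ is a bounded function of $y$, with bounded derivatives near $y=I$. It differs from its Taylor polynomial of degree five in $y-I$ by at most $c\|y-I\|^6$. By (3.4), this remainder has expectation $O(\delta^3)$.

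It remains to see that each monomial in the entries of the $y_j$ and $y_j^*$ has the same mean for $x'$ and $x''$. An entry of $x_i^*x_j$ is obtained by letting $(x_i^*)^{-1}$ act on a covector, letting $x_j$ act on a vector, and applying the invariant pairing. So every such monomial has the form $\ell\Phi u$, with $\ell\in\mathcal I$ and suitable tensor product representations.

Normalize the maps onto $\mathbb H$ at a point of $U$. As the domain varies between $U$ and $D$, the point $(w,a)$ stays in a compact set of admissible configurations, by Schwarz's lemma and normality. By (3.2) and Proposition 3.1, the two paths in Lemma 3.2 have length $O(\delta)$. They have the same endpoints, so they are homotopic for small $\delta$. Flatness makes their parallel transports equal. This proves (4.1).

*Step 2: one chain.* Compare a given flow with a radial flow along the same chain, based at any $z_0\in U$. Cut the chain into $O(1/\delta)$ pieces of duration at most $\delta$ for the given flow. By (3.2), their radial durations are $O(\delta)$. Replace the increments one at a time. The total error is $O(\delta^2)$, so the two laws agree.

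*Step 3: two chains.* Let $(D_s)$ and $(D'_t)$ be chains in radial time with the same base point. Both have duration $T=\tau_{D,U}(z_0)$. Let $D_{s,t}$ be the component of $D_s\cap D'_t$ containing $U$. It is simply connected. For $s<s'$,
$$\mathcal G_{D_s\cap D'_t}-\mathcal G_{D_{s'}\cap D'_t}\le\mathcal G_{D_s}-\mathcal G_{D_{s'}}.$$
Indeed, the right side is the mass of Brownian paths that stay in $D_s$ but not in $D_{s'}$, and the left side counts only those that also stay in $D'_t$. Letting both arguments tend to $z_0$, we get $\tau_{D_{s,t},D_{s',t}}(z_0)\le s'-s$. The same holds in $t$.

Put a grid of mesh $\delta=T/m$ on $[0,T]^2$. Each edge gives a chain of radial duration at most $\delta$. Its radial flow has bounded $S_i$, because $|g_V|\le|g_U|$ on $U$ when $V\supset U$. Each monotone lattice path from $(0,0)$ to $(T,T)$ gives a chain from $D$ to $U$. The two extreme paths give $(D_s)$ and $(D'_t)$. One is turned into the other by $m^2$ moves, each across a single square. By (4.1), the total error is $O(m^2\delta^3)$, which tends to zero. □

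Denote this law on $\mathcal H(U)$ by $\mu_{D,U}$. It is conformally invariant, and invariant under conjugation by $G$.

Let $W\subset U$ be sets in $\mathcal U$, and let $\mu,\nu$ be laws on $\mathcal H(U)$ and $\mathcal H(W)$. Suppose $\nu$ is invariant under conjugation by locally constant maps $U\to G$. We write $\nu*\mu$ for the law of $F^*\hat hF$, where $F^*F\sim\mu$ and $\hat h\sim\nu$ are independent. It does not depend on the choice of root. The operation is associative and weakly continuous. Concatenating chains gives, for domains $W\subset U\subset D$,
$$\mu_{D,W}=\mu_{U,W}*\mu_{D,U}.\tag{4.2}$$
By (3.5), the integrals of $\phi((h(z_i))_i)$ against $\mu_{D,U}$ and $\mu_{D,W}$ differ by at most $c_\phi\sum_i\tau_{U,W}(z_i)$. We call this the *Lipschitz bound*.

LEMMA 4.1. *Let $U_n\subset D_n$ and $U\subset D$ be domains, with $D_n\to D$ and $U_n\to U$ at $z_0$. Then $\mu_{D_n,U_n}\to\mu_{D,U}$ on compact subsets of $U$.*

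PROOF. The maps $g_D^{-1}\circ g_{D_n}$ tend to the identity, so by conformal invariance we may assume that $D_n=D$. Compare both laws with $\mu_{D,P}$, where $P\Subset U$ is a domain, by the Lipschitz bound. Then let $P\uparrow U$. Tightness follows from (3.7). □

**5. Cutting along graphs.** In Sections 5 and 6, $D$ is a bounded domain.

LEMMA 5.1. *Let $W\subset V\subset D$, where $V$ is a domain and $W\in\mathcal U$. Put $K=V\cap\partial W$. If $z\in W$ and $\operatorname{dist}(z,K)\ge r$, then*
$$\tau_{V,W}(z)\le c_{r,D}\operatorname{hm}_W(z,K)\,\sup_{y\in K}\min\{\operatorname{dist}(y,\partial V),\operatorname{dist}(z,\partial V)\}^{1/2},$$
*where $\operatorname{hm}$ is harmonic measure.*

PROOF. We have $\tau_{V,W}(z)=\int_K\mathcal G_V(y,z)\operatorname{hm}_W(z,dy)$. Apply Beurling's estimate [10] to the symmetric function $\mathcal G_V$. □

A *graph* in $D$ is a finite set $\Gamma$ of closed line segments, called edges, with three properties. Their relative interiors lie in $D$, they meet only at endpoints, and their union with $\partial D$ is connected. Then $D_\Gamma=D\setminus\bigcup\Gamma$ belongs to $\mathcal U$. Its components are the *faces*. After subdivision, the union of two graphs is a graph.

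We explore $\Gamma$ edge by edge. An unexplored edge $e$ is *available* if one of its endpoints lies on $\partial D$ or on an explored edge. Some edge is available until all are explored, and an available edge stays available. The interior of such an edge lies in a current face $V$.

If only one endpoint of $e$ is outside $V$, then $V\setminus e$ is a domain. We call $e$ a *slit* and put $K_{V,e}=\mu_{V,V\setminus e}$. Otherwise $e$ is a *crosscut*, and $V\setminus e$ has two components. For an open subsegment $J$ of $e$, away from its ends, the set $V_J=V\setminus(e\setminus J)$ is a domain. We call $J$ a *gap*.

LEMMA 5.2. *As $J$ shrinks to an interior point $y$ of the crosscut $e$, the restriction of $\mu_{V,V_J}$ to $V\setminus e$ converges to a law $K_{V,e}$ that does not depend on $y$.*

PROOF. Fix points $z_i\in V\setminus e$ and a test function $\phi$. Let $\Lambda(J)$ be its integral against $\mu_{V,V_J}$. For gaps in a fixed compact part of the interior of $e$, we have $\operatorname{hm}_{V\setminus e}(z_i,J)\le c|J|$, since $e$ is straight. Lemma 5.1 and the Lipschitz bound give
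$$|\Lambda(J)-\Lambda(J')|\le c|J|^{3/2},\qquad J'\subset J.$$
So the limit $\Lambda(y)$ exists, and $|\Lambda(y)-\Lambda(y')|\le c|y-y'|^{3/2}$. Therefore $\Lambda(y)$ is constant. Tightness follows from (3.7). □

By Lemma 4.1, the marginal of $K_{V,e}$ in a component $V'$ of $V\setminus e$ is $\mu_{V,V'}$. We extend $K_{V,e}$ by the constant $I$ to the other current faces. Composing these laws, edge after edge, gives a law on $\mathcal H(D_\Gamma)$.

PROPOSITION 5.1. *This law does not depend on the order of exploration, and is unchanged by subdivision.*

PROOF. By induction on the number of unexplored edges, it suffices to interchange two edges $e,e'$ that are available at the same time. If they lie in different faces, both orders use independent samples in those faces. So suppose that they lie in one face $V$, and put $W=V\setminus(e\cup e')$.

*Case 1: $e$ and $e'$ share an endpoint $y\in V$.* Then $e$ is a slit of $V$, and $e'$ is a crosscut of $V\setminus e$. By (4.2), exploring $e$ and then $e'$ gives the limit of $\mu_{V,W\cup J}$ as a gap $J\subset e'$ shrinks. By Lemma 5.2 we may place $J$ within distance $\varepsilon$ of $y$. Then $W\cup J$ lies in the domain $V_\varepsilon=W\cup B(y,\varepsilon)$. By Lemma 5.1, $\tau_{V_\varepsilon,W}\to0$. The Lipschitz bound shows that our law is $\lim_{\varepsilon\to0}\mu_{V,V_\varepsilon}$ restricted to $W$. This is symmetric in $e$ and $e'$.

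*Case 2: $e$ and $e'$ are disjoint in $V$.* Put $A=e\setminus J$ and $A'=e'\setminus J'$, with no gap in an edge that is a slit. Then $V\setminus(A\cup A')$ is a domain. By Lemma 5.1 and the Lipschitz bound, $\mu_{V,V\setminus(A\cup A')}$ converges on $W$ as both gaps shrink to fixed points, at any relative speed. We show that the limit is the law obtained by exploring $e$ first. The proposition then follows by symmetry.

Fix $J'$ and write
$$\mu_{V,V\setminus(A\cup A')}=\mu_{V\setminus A,V\setminus(A\cup A')}*\mu_{V,V\setminus A}.$$
Suppose $e$ is a crosscut. Let $V^\pm$ be its two sides, with $e'$ in $V^+$. As $J$ shrinks, the right factor tends to $K_{V,e}$ on $V\setminus e$. On $V^+\setminus A'$ the left factor tends to $\mu_{V^+,V^+\setminus A'}$, by Lemma 4.1. On $V^-$ it tends to the constant $I$, by (3.7), because there
$$\tau_{V\setminus A,V\setminus(A\cup A')}\le\tau_{V\setminus A,V^-}\to0.$$
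The roots in the right factor are tight, and their subsequential limits are roots on $V\setminus e$. The limit of the left factor is invariant under conjugation on each side separately. So the composition converges to $\mu_{V^+,V^+\setminus A'}*K_{V,e}$. If $e$ is a slit, this formula holds at once with $V^+=V\setminus e$. Now let $J'$ shrink.

For subdivision, explore the two halves of an edge consecutively and use (4.2). If the edge is a crosscut, place the gap in the second half. □

Call this law $\mu_{D,D_\Gamma}$. If $\Gamma\subset\Gamma'$, we may explore $\Gamma$ first. Hence
$$\mu_{D,D_{\Gamma'}}=\Big(\bigotimes_{V\text{ face of }\Gamma}\mu_{V,V\cap D_{\Gamma'}}\Big)*\mu_{D,D_\Gamma}.\tag{5.1}$$
The marginal of $\mu_{D,D_\Gamma}$ in a face $V$ is $\mu_{D,V}$, so the one-point laws are still those of Lemma 3.1.

We record one more fact. Open a small gap in each edge that is a crosscut in some fixed exploration. This produces domains $V_n\supset D_\Gamma$. By Lemma 5.1,
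$$V_n\to D_\Gamma\quad\text{at every point of }D_\Gamma.\tag{5.2}$$

**6. Construction of the field.** For $\Gamma\subset\Gamma'$, formula (5.1) couples $h\sim\mu_{D,D_\Gamma}$ with $h'=F^*\hat hF\sim\mu_{D,D_{\Gamma'}}$.

LEMMA 6.1. *In this coupling, $h$ is a.s. a measurable function of $h'$.*

PROOF. Let $h,\tilde h$ be conditionally independent copies given $h'$. On a face $V$ of $\Gamma$, the function $u(z)=\mathbf E\,d(h(z),\tilde h(z))$ is continuous and subharmonic. Off the new edges, (3.7) gives
$$u\le2\,\mathbf E\,d(h,h')\le c(\tau^{1/2}+\tau),\qquad\tau=\tau_{V,V\cap D_{\Gamma'}}.$$
Let $z\in V$ and $r=\operatorname{dist}(z,\partial V)$. For $w\in B(z,r/2)$, Koebe's theorem gives
$$\tau(w)\le\log4+\sum_{e\in\Gamma'\setminus\Gamma}\log^+\frac{2r}{\operatorname{dist}(w,e)}.$$
The average of the right side over this disc is bounded independently of $z$. So $u$ is bounded. By Lemma 5.1, $\tau\to0$ at every point of $\partial V$ except the finitely many endpoints of new edges. Lindelöf's maximum principle [10] gives $u=0$. Thus $h=\tilde h$ a.s. □

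By (5.1), the maps provided by Lemma 6.1 compose correctly for $\Gamma\subset\Gamma'\subset\Gamma''$. The graphs form a directed set. Kolmogorov's theorem therefore gives a process $(h_{D_\Gamma})$ whose laws along increasing sequences are given by (5.1).

Call a set *polygonal* if it is a union $P$ of faces of some $\Gamma$, and put $h_P=h_{D_\Gamma}|_P$. Passing to the union of two graphs shows that this is well defined. It also shows that for polygonal $W\subset U$,
$$\mathbf E\,d(h_U(z),h_W(z))^2\le c(\tau+\tau^2),\qquad\tau=\tau_{U,W}(z).\tag{6.1}$$

Any $U\in\mathcal U$ contained in $D$ is an increasing union of polygonal sets $P_n\Subset U$, each consisting of at most one Jordan polygon in every component of $U$. By (6.1) and tightness, $h_{P_n}$ converges in probability, locally uniformly, to a flat map $h_U$. Any two exhaustions interlace, so the limit does not depend on the choice. Estimate (6.1) extends to all $W\subset U$. Comparing with a domain compactly contained in $U$, we obtain
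$$U_n\to U\text{ at }z\quad\Longrightarrow\quad h_{U_n}(z)\to h_U(z)\text{ in probability}.\tag{6.2}$$
Let $\mathbf P_D$ be the law of this field, and let $\mu_{D,U}$ be the law of $h_U$. By Lemma 4.1, this agrees with the earlier notation. For disconnected $D$, define $\mathbf P_D$ by (C).

LEMMA 6.2. *If a field in $D$ has the same laws of pairs $(h_U,h_W)$, $W\subset U$, as $\mathbf P_D$, then its law is $\mathbf P_D$.*

PROOF. The functional relations in Lemma 6.1 and the convergence $h_{P_n}\to h_U$ are properties of such pairs. Together with the laws $\mu_{D,D_\Gamma}$, they determine all finite-dimensional distributions. □

PROOF OF THEOREM 2.1. The one-point laws and (D) follow from Lemma 3.1 and (3.7).

We first prove (B) for normalized roots. Let $U$, $V_j\supset U$ and $W_l\subset U$ be finitely many polygonal sets. Choose a graph $\Gamma$ that contains graphs defining $U$ and all the $V_j$. None of these graphs meets $U$, so we can keep $U$ a union of faces. Let $\Gamma_l$ be the union of $\Gamma$ with a graph defining $W_l$, and put $\Gamma'=\bigcup_l\Gamma_l$.

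By Lemma 6.1, the $h_{V_j}$ are functions of $h_{D_\Gamma}$. By (5.1), $\hat h_{U\cap D_{\Gamma'}}$ is independent of $h_{D_\Gamma}$ and has the law prescribed by $\mathbf P_U$. Apply (5.1) to $\Gamma\subset\Gamma_l\subset\Gamma'$, and Lemma 6.1 in each component of $U$. It follows that $\hat h_{W_l}$ is the same function of $\hat h_{U\cap D_{\Gamma'}}$ as under $\mathbf P_U$. This proves (B) for polygonal sets.

For general $U$ and $V_j\supset U$, take exhaustions $P_n\uparrow U$ and $P_{j,n}\uparrow V_j$ with $P_{j,n}\supset P_n$. Let the $W_l\Subset U$ be polygonal. The normalized roots of $h_{P_n}$ converge to that of $h_U$. Moreover, the law of $(h_{W_l})_l$ under $\mathbf P_{P_n}$ tends to its law under $\mathbf P_U$. To see this, apply the polygonal case inside $U$, where $h_{P_n}\to I$. We may therefore pass to the limit, and then approximate general $W_l$ by (6.2).

By Lemma 6.2, $\mathbf P_U$ is invariant under conjugation by locally constant maps $U\to G$. So (B) holds for every measurable root.

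Now let $U\subset D$ and let finitely many points of $U$ be given. Exhausting $U$ and using (5.2), we find *domains* $V_n\subset D$ with $V_n\to U$ at each of the points. By (6.2), the law $\mu_{D,U}$ at those points is the limit of $\mu_{D,V_n}$. This description is conformally invariant, so $\mu_{D,U}$ is conformally invariant. By (B) and (C), so are the laws of nested pairs. Lemma 6.2 gives (A). Finally, we use (A) to define $\mathbf P_D$ for unbounded domains. □

REMARK. The field is local: $h_{D_{\Gamma\cup\Gamma'}}$ is a function of $(h_{D_\Gamma},h_{D_{\Gamma'}})$. To see this, repeat the proof of Lemma 6.1 in a face $V$ of $\Gamma\cup\Gamma'$, with $\tau=\min\{\tau_{D_\Gamma,V},\tau_{D_{\Gamma'},V}\}$. This function is at most $\log4$ and tends to zero on $\partial V$ away from the vertices.

**7. Uniqueness.**

PROOF OF THEOREM 2.2. Let $h$ be any free field with target $X$, where $G$ is semisimple. We find a covariance from the effect of removing one small half-disc, and then remove many of them.

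*Step 1: a moment bound.* For $H\in\mathfrak p$ and a unit vector $v$, the function $s\mapsto\int_G\log|e^{sH}qv|\,dq$ is convex. Its derivative at zero is an invariant linear form in $H$, which vanishes by semisimplicity. So $\int_G\log|xqv|\,dq\ge0$ for all $x\in G_{\mathbb C}$. Applying this to top singular vectors of $F$ and $(F^*)^{-1}$, we get
$$\int_G|F^*q^*\hat hqF|\,dq\ge|F^*F|,\qquad F\in G_{\mathbb C},\ \hat h\in X.$$
By (B) and Jensen's inequality, $\mathbf E|h_U(z)|^2$ increases when $U$ decreases.

Let $\sigma(r)=\mathbf E|h_{r\mathbb D}(0)|^2$ under $\mathbf P_{\mathbb D}$. By (A) and (B), $\sigma(r^2)\le4\sigma(r)$. So by (D), $\sigma$ is finite on $(0,1)$. Let $z\in W\subset U$, and map the component of $z$ in $U$ onto $\mathbb D$ with $z\mapsto0$. The image of $W$ contains a disc $r\mathbb D$, where $r>0$ depends only on $\tau=\tau_{U,W}(z)$ and tends to 1 as $\tau\to0$. Therefore
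$$\mathbf E\,d(h_U(z),h_W(z))^2\le\tilde\sigma(\tau),\tag{7.1}$$
with $\tilde\sigma$ locally bounded and $\tilde\sigma(0+)=0$. In particular, $h$ satisfies (6.2).

*Step 2: one half-disc.* Take $D=\mathbb H$ and $U=\mathbb H\cap\mathbb D$, and put $m(w)=|h_U(w)|$. By (7.1), $\mathbf Em(w)^2$ is bounded for $|w|\le3/4$ and tends to zero there as $\operatorname{Im}w\to0$. Bound the subharmonic function $m$ by its Poisson integral in $\{|w|<3/4,\ \operatorname{Im}w>\eta\}$. Along a sequence $\eta\to0$, the contribution of the bottom side tends to zero a.s. We obtain
$$m(w)\le L\operatorname{Im}w,\qquad|w|\le1/2,\qquad\text{where }L=4+c\int_{\mathbb H\cap\{|w|=3/4\}}m\,|dw|.\tag{7.2}$$
Here $\mathbf EL^2<\infty$.

By (7.2), a root of $h_U$ extends holomorphically to $|w|<1/2$ through the reflection $F(\bar w)=(F(w)^*)^{-1}$. It is $G$-valued on the real axis, and we choose it so that $F(0)=I$. It is bounded by $e$ on $|w|<2/L$. Cauchy's estimates give a constant $c_0>0$ such that
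$$F(w)=\exp\big(iwA_1+iw^2A_2+O(L^3|w|^3)\big),\qquad L|w|\le c_0,\tag{7.3}$$
where $A_j\in\mathfrak p$ and $\|A_j\|\le cL^j$. The law of $F$ is invariant under conjugation by $G$. Hence $\mathbf EA_1=\mathbf EA_2=0$, and
$$\Omega:=\tfrac12\mathbf E[A_1\otimes A_1]$$
is a covariance.

Let $h^\circ$ be the field of Theorem 2.1 for this $\Omega$, and define $F^\circ,A^\circ_j$ in the same way. We have
$$\tau_{\mathbb H,U}(iy)=\log\frac{1+y^2}{1-y^2}\sim2y^2,\qquad y^{-1}\log h^\circ_U(iy)\to-2A_1^\circ.$$
By (7.2) the second convergence holds in $L^2$. Since $\mathbf E(\log\Xi_\tau)^{\otimes2}=4\tau\Omega+o(\tau)$, we get $\mathbf E[A_1^\circ\otimes A_1^\circ]=2\Omega$ as well.

Let $\tilde\phi$ be a function on $G_{\mathbb C}^n$ whose right-invariant derivatives of orders $0$ to $3$ are bounded. Let $s_1,\dots,s_n$ be bounded points of $\mathbb H$. Expand $\tilde\phi((F(\varepsilon s_i))_i)$ to second order in $\varepsilon$ by (7.3). The terms are linear in $A_1$, $A_2$ and $A_1\otimes A_1$. The remainder is at most $c\min\{(L\varepsilon)^2,(L\varepsilon)^3\}$; for $L\varepsilon$ bounded below this follows from the boundedness of $\tilde\phi$. By dominated convergence,
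$$\mathbf E\tilde\phi((F(\varepsilon s_i))_i)-\mathbf E\tilde\phi((F^\circ(\varepsilon s_i))_i)=o(\varepsilon^2),\tag{7.4}$$
uniformly for given bounds on $\tilde\phi$ and the $s_i$.

*Step 3: many half-discs.* Now let $U\subset D$ be any domains, joined by a chain in radial time $T$ with measures $\rho_t$. Put $\delta=T/m$ for a large integer $m$, and define $\varepsilon$ by $\delta=\log\frac{1+\varepsilon^2}{1-\varepsilon^2}$. Choose $\zeta_1,\dots,\zeta_m\in\partial\mathbb D$ so that the measure with mass $\delta$ at each $(k\delta,\zeta_k)$ tends weakly to $\rho_t(d\zeta)dt$. Define $V_0=D$ and
$$f_k=i\varepsilon S(g_{V_{k-1}},\zeta_k):V_{k-1}\to\mathbb H,\qquad V_k=f_k^{-1}(\mathbb H\cap\mathbb D).$$
The map $w\mapsto w/(1+w^2)$ sends $\mathbb H\cap\mathbb D$ onto $\mathbb H$. Expanding it shows that
$$g_{V_k}=g+\delta\,g\,S(g,\zeta_k)+O(\delta^2),\qquad g=g_{V_{k-1}},$$
uniformly while $g$ stays in a compact subset of $\mathbb D$. This is an Euler scheme for the equation in Proposition 3.1. By the Arzelà–Ascoli theorem and uniqueness for that equation, $V_m\to U$ at $z_0$. Also $f_k/\varepsilon$ is uniformly bounded on compact subsets of $U$.

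By (A) and (B), $h_{V_m}$ has, in law, the root
$$F_m(f_m(z))\cdots F_1(f_1(z)),$$
where the $F_k$ are independent copies of the root $F$ from Step 2. The same holds for $h^\circ$ with copies of $F^\circ$.

Fix points $z_i\in U$ and $\phi$ as in Section 4. Replace the factors by copies of $F^\circ$ one at a time, starting from the left. At each stage the test function is $\tilde\phi(x)=\mathbf E\phi(YxY')$, where $Y$ is a product of factors already replaced. By (3.7), the moments of $Y^{\pm1}$ are uniformly bounded. Right-invariant derivatives of $\tilde\phi$ involve only $\operatorname{Ad}Y$ and the right-invariant derivatives of $\phi$. They are therefore bounded, whatever the law of $Y'$. By (7.4), the total error is $m\cdot o(\varepsilon^2)=o(1)$. By (6.2), $h_U$ and $h^\circ_U$ have the same law.

*Step 4.* Approximation by domains, as at the end of Section 6, extends this to all $U\in\mathcal U$ contained in a bounded domain $D$. By (B) and (C), nested pairs have the same laws for $h$ and $h^\circ$. Lemma 6.2, with (A) and (C), identifies the two families. Finally, the law of $\Xi$ determines $\Omega$. □

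**8. Correlations, chaos and reversibility.**

PROOF OF THEOREM 2.3. Two admissible sets $U$ contain a common union $W$ of small disjoint discs around the $z_i$. Given $\mathcal F_U$, the variables $\hat h_W(z_i)$ are independent by (C). So (3.7) shows that $U$ and $W$ give the same $\mathcal C_D$. By (A), for a conformal map $g:V\to\mathbb H$,
$$\mathcal C_V(z)=\prod_i|g'(z_i)|^{-2c_i}\,\mathcal C_{\mathbb H}(g(z_1),\dots,g(z_n)).\tag{8.1}$$

The matrix $\mathcal C_V$ commutes with the diagonal action of $G$. Take $\pi_{n+i}$ dual to $\pi_i$. Then $\ell_V(u\otimes v^*)=v^*\mathcal C_Vu$ defines an element of $\mathcal I$. For the chordal flow from $\mathbb H$ with constant driving function $x\in\mathbb R$, property (B) and Lemma 3.2 give
$$\ell_{\mathbb H}=\ell_{D_t}\mathbf E\Phi_t=\ell_{D_t}\Theta_t.$$
Let $\Psi(w)$ be a local invertible solution of $d\Psi=2\sum_{i<j}\Omega_{ij}\,d\log(w_i-w_j)\,\Psi$. By (3.8), for small $t$,
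$$\Theta_t=\prod_{i\le n}|a_i|^{2c_i}\,\Psi(w(t))\Psi(w(0))^{-1}.$$
Comparing with (8.1), we see that $\ell_{\mathbb H}(w)\Psi(w)$ is constant along the integral curves of each vector field $(2/(w_i-x))_{i\le n}$.

These fields span $\mathbb C^n$ over $\mathbb R$. Indeed, a rational function $\sum_i\big(b_i/(w_i-x)+\bar b_i/(\bar w_i-x)\big)$ that vanishes for real $x$ has all $b_i=0$. The flows of $2n$ independent fields give a local chart, so $\ell_{\mathbb H}\Psi$ is locally constant. Hence $\ell_{\mathbb H}$ is smooth and
$$d\ell_{\mathbb H}=-2\ell_{\mathbb H}\sum_{i<j}\Omega_{ij}\,d\log(w_i-w_j).$$
Since $E_a$ acts in a dual factor by $v^*\mapsto-v^*\pi_j(E_a)$, this is (2.1). □

PROOF OF THEOREM 2.4. Put $M_\Gamma(dz)=R(z,D_\Gamma)^{2c_\pi}\pi(h_{D_\Gamma}(z))\,dz$. By (B) and (3.7), this is a martingale indexed by the directed set of graphs. We bound it in $L^p$, for $1<p<4/\gamma^2$, by a version of Kahane's comparison argument [15].

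Along a flow, let $m_i(t)=R(z_i,D_t)^{2c_\pi}\operatorname{tr}\pi(h_t(z_i))$. By the analogue of (3.6) in the representation $\pi$,
$$dm_i=2m_i\sum_aq_{ia}\int P_i\,B^a(dt,d\zeta),\qquad q_{ia}=\frac{\operatorname{tr}\pi(F_t)^*\pi(E_a)\pi(F_t)}{\operatorname{tr}\pi(F_t)^*\pi(F_t)}\bigg|_{z_i}.$$
The vector $(q_{ia})_a$ is a convex combination of vectors $(\langle v,\pi(E_a)v\rangle)_a$ with $|v|=1$. Its length is thus at most $\gamma/2$. For a radial flow $P_i\ge0$, so
$$d\langle m_i,m_j\rangle\le\gamma^2m_im_j\int P_iP_j\,d\rho_t\,dt.\tag{8.2}$$

Let $(N_i^t)_i$ be centered Gaussian with covariance $(\mathcal G_{D_t}-\mathcal G_{D_T})(z_i,z_j)$. For weights $b_i\ge0$, put
$$u(t,x)=\mathbf E\Big(\sum_ib_ix_i\,e^{\gamma N_i^t-\gamma^2\mathbf E(N_i^t)^2/2}\Big)^p.$$
All second derivatives $\partial_i\partial_ju$ are nonnegative. By (3.2), $u$ solves the backward equation corresponding to equality in (8.2). So $u(t,m(t))$ is a nonnegative supermartingale, and $\mathbf E(\sum_ib_im_i(T))^p\le u(0,m(0))$.

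The variables $N^0_i$ are the values of the harmonic extension into $D_T$ of a GFF in $D$. Pass from Riemann sums to integrals, and apply Jensen's inequality. For $0\le f\in C_c(D)$ we get
$$\mathbf E\Big(\int_{D_T}fR(\cdot,D_T)^{2c_\pi}\operatorname{tr}\pi(h_T)\,dz\Big)^p\le\mathbf E\Big(\dim\pi\int fR(\cdot,D)^{2c_\pi}\,d\mathcal M_\gamma\Big)^p.$$
Here $\mathcal M_\gamma$ is the Gaussian multiplicative chaos of the GFF with Lebesgue measure as its mean. The right side is finite for $p<4/\gamma^2$ [4, 15]. By (5.2), (6.2) and Fatou's lemma, the same bound holds for $\operatorname{tr}M_\Gamma(f)$.

Hence $M_\Gamma(f)$ converges in $L^p$ for every $f\in C_c(D)$. The limits define a random measure $M^D$ with values in nonnegative matrices.

Let $f\in C_c(U)$, and choose a polygonal $P$ with $\operatorname{supp}f\subset P\subset U$. If $\Gamma$ contains a graph defining $P$, then $M_\Gamma=\pi(F)^*\hat M_\Gamma\pi(F)$ on $P$, where $\hat M_\Gamma$ is built from $\hat h_{P\cap D_\Gamma}$. The measures $\hat M_\Gamma$ approximate $M^U$ on $P$, and they are independent of $\mathcal F_U$. Passing to the limit gives the Markov decomposition, and taking conditional means gives (2.2).

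If $D\setminus U$ has zero area, (2.2) extends to all $f\in C_c(D)$, because $\mathbf EM^D$ is absolutely continuous. Couple the fields in $D$ and $D'$ through $\psi$. Then $M^{D'}$ and the image of $|\psi'|^{2+2c_\pi}M^D$ have the same conditional mean given each $\mathcal F_{D'_\Gamma}$. These $\sigma$-algebras form a directed family that generates the field. So the two measures are equal. □

PROOF OF THEOREM 2.5. We may take $D=\mathbb H$, $a=0$ and $b=\infty$. The trace exists and is transient [20]. Condition on it, and let $D_t$ be the unbounded component of $\mathbb H\setminus\beta[0,t]$. Equation (2.3) is then the chordal flow along $(D_t)$. By Theorem 4.1, $F_t^*F_t$ has law $\mu_{\mathbb H,D_t}$. For $z\notin\beta$ the limit $h^\beta(z)$ exists, since $F_t(z)^*F_t(z)$ is a copy of $\Xi$ run for the finite time $\tau_{\mathbb H,\mathbb H\setminus\beta}(z)$.

Fix finitely many points off $\beta$, and let $T_1$ be the first of their swallowing times. As $t\uparrow T_1$, the domain $D_t$ converges to $U_1=\mathbb H\setminus\beta[0,T_1]$ at each of the points. If $T_1=\infty$, we read this as $U_1=\mathbb H\setminus\beta$. By (6.2), the limiting flat maps on the components containing the points have the joint law given by $\mu_{\mathbb H,U_1}$.

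For $\kappa\le4$ we have $T_1=\infty$, and the first assertion follows. For $\kappa>4$, the later increments $F_tF_{T_1}^{-1}$ form an independent flow in the unbounded component of $U_1$. The first assertion follows from (B) and (C) by induction on the number of points.

The range of $\beta$ has the same law in both directions, by [22] for $\kappa\le4$ and by [18] for $4<\kappa<8$. The conditional law of $h^\beta$ depends only on this range. Therefore the pair has the same law in both directions. □
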